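# Strong KPZ universality for a 1D growth surface with a general driving function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the surface $\partial_th=\frac12\partial_x^2h+H(\partial_xh)+\xi$. The noise $\xi$ is Gaussian, white in time and smooth in space, and $H$ is a Lipschitz, strictly convex function such as $\sqrt{1+p^2}$. Neither the noise nor the nonlinearity is small, and there is no Cole–Hopf transform or explicit invariant measure. For almost every slope, we prove that the height has variance of order $t^{2/3}$ and converges after rescaling to the KPZ fixed point. Jointly over initial conditions, the limit is the directed landscape. The proof starts from an integration by parts along translations of the noise. Its central step is a planting argument showing that the resulting Stein kernel acts as a constant on large scales.

## 1 Introduction

### 1.1 Models and main results

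The surfaces of Adhikari and Chatterjee [AC] and of Liu, Luo, Wu and Zong [LLWZ] evolve by local averaging, a general function of the gradient, and a noise whose strength tends to zero. We take the continuum form of this rule and keep the noise fixed.

**Definition 1.1.** Let $W$ be space-time white noise and let $\xi=\rho*W$, with convolution in space. The height function solves
$$\partial_th=\tfrac12\partial_x^2h+H(\partial_xh)+\xi,\qquad x\in\mathbb R.\tag{1.1}$$

We assume the following.

- **Noise.** $\rho\in C_c^\infty(\mathbb R)$ is even, nonzero, and nonincreasing on $[0,\infty)$.
- **Driving function.** $H\in C^2$, $|H'|\le L$, and $H''(p)\ge c(1+|p|)^{-q}$ for some $L,c,q>0$.

The main example is the normal growth rule $H(p)=\beta\sqrt{1+p^2}$ of Kardar, Parisi and Zhang [KPZ], with any $\beta>0$.

Let $U_p$ be the solution with $U_p(0,x)=px$.

**Theorem 1.2.** *The velocity $v(p)=\lim_{t\to\infty}\mathbb EU_p(t,0)/t$ exists. On every compact interval, $v(p)-cp^2$ is convex for some $c>0$.*

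Call $\theta$ *regular* if $v(\theta+\delta)=v(\theta)+v'(\theta)\delta+\frac\lambda2\delta^2+o(\delta^2)$ for some $\lambda$. By Theorem 1.2, Lebesgue-almost every $\theta$ is regular, and $\lambda>0$ at every regular $\theta$.

Let $\mathcal L$ be the directed landscape [DOV]. Then $\mathfrak h_t\varphi(y)=\max_x[\varphi(x)+\mathcal L(x,0;y,t)]$ is the KPZ fixed point [MQR, NQR]. Put
$$\sigma_N^2=\frac{\operatorname{Var}U_\theta(N,0)}{\operatorname{Var}(\mathfrak h_10)(0)},\qquad L_N=\sqrt{2\lambda N\sigma_N}.$$
For Lipschitz $\varphi$, start (1.1) from $\theta x+\sigma_N\varphi(x/L_N)$ and set
$$F_N^\varphi(t,x)=\frac{h(Nt,y)-\theta y-v(\theta)Nt}{\sigma_N},\qquad y=L_Nx-v'(\theta)Nt.$$

**Theorem 1.3.** *Let $\theta$ be regular. Then $\sigma_N/N^{1/3}$ is slowly varying and stays between two positive constants as $N\to\infty$. Moreover,*
$$F_N^\varphi(t,\cdot)\ \Longrightarrow\ \max_x\,[\varphi(x)+\mathcal L(x,0;\cdot,t)]$$
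*locally uniformly. The convergence is joint over finitely many $\varphi$ and $t>0$, with one and the same $\mathcal L$.*

In particular,
$$\mathbb P\big(U_\theta(N,0)-v(\theta)N\le r\sigma_N\big)\longrightarrow F_{\rm GOE}(4^{1/3}r).$$

We do not prove that $\sigma_N/N^{1/3}$ converges, or that a prescribed slope such as $0$ is regular. The proof uses Gaussian noise and continuous translations, so it does not cover the lattice recursion of [AC, LLWZ].

### 1.2 Background and related results

For a general driving function, the known scaling limits require a parameter that tends to zero. On the lattice, noise of size $N^{-1/4-\varepsilon}$ gives the additive stochastic heat equation [LLWZ], and noise of size $N^{-1/4}$ gives the KPZ equation [AC]. For (1.1) with a weak nonlinearity, the KPZ equation was obtained in [HQ, HX]. The strong universality conjecture concerns fixed parameters. Bakhtin and Khanin [BK] discuss it for forced Hamilton–Jacobi equations, and the walks used below are their generalized polymers.

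Convergence to the KPZ fixed point or the landscape is known for solvable models and certain perturbations of them [MQR, DOV, DV, QS, Vir, Wu, DZ]. Kołodziejek, Sorensen and Zeng [KSZ] prove variance bounds of order $t^{2/3}$ for a wide class of recursions with product invariant measures. They also report December 2026 preprints of Armstrong and of Bou-Rabee, Yang and Zhang on landscape limits for planar first- and last-passage percolation. The last-passage preprint passes through a Brownian limit of the Busemann function. We know these preprints only from that account. Their models are maxima or minima of sums along paths, and (1.1) has no such exact structure.

Several ideas below have precedents.

- Gu and Quastel [GQ] used Gaussian integration by parts and Stein's method to show that Brownian motion is invariant for the white-noise KPZ equation. Proposition 3.2 is in that spirit.
- Proposition 3.4 adapts the variance and exit-point argument of [CG, BS].
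- Section 5 uses local modifications of the environment, as in [vdBK, Kes].
- Section 6 exchanges one thin time slab at a time, as in [DZ]. Formula (6.3) is a form of the Rains–EJS identity [EJS].

### 1.3 Proof strategy

Translating the noise is a rotation of Gaussian space. Integrating by parts along it gives
$$\mathbb E\big[\Phi\cdot(\partial_xU_p(t,y)-p)\big]=\sum_i\mathbb E\big[\partial_i\Phi\cdot K(y,x_i)\big]$$
for any function $\Phi$ of the heights at $x_1,\dots,x_n$. The kernel $K$ is accumulated where two backward walks meet. At large distances it is bounded above and below. This yields the exponents, and shows that subsequential limits are random directed metrics.

If $K(y,x)$ were a constant times $\operatorname{sgn}(x-y)$, the height profile would be Brownian. Two walks have only one first meeting, so no law of large numbers is available. Instead, we change the noise in a thin slab where the walks nearly meet. The change forces them through two close points determined by the later noise. It does not affect macroscopic quantities, but it replaces $K$ by the kernel of a typical pair. Hence the conditional mean of $K$ given the limit metric is constant.

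Finally, we show that a local metric preserving Brownian motion agrees with $\mathcal L$ up to $o(\varepsilon)$ on a slab of thickness $\varepsilon$.

### 1.4 Structure of the paper

Section 2 deduces Theorem 1.3 from three theorems, which are proved in Sections 4, 5 and 6. Section 3 contains the a priori bounds and the proof of Theorem 1.2. One regularity lemma is deferred to Appendix A.

### 1.5 Notations

We write $A\lesssim B$ for $A\le CB$. A family has *bounded moments* if each $L^n$ norm is bounded uniformly over the family. A quantity is *negligible* if it is smaller than every power of the relevant small parameter. The symbols $\mathbb P,\mathbb E$ refer to the noise, and $\mathsf P,\mathsf E$ to walks in a fixed noise. We put
$$u=\partial_xh,\qquad \Delta_\delta v(p)=v(p+\delta)+v(p-\delta)-2v(p),\qquad\langle x,y\rangle=(1+|x|+|y|)^{1/100}.$$
The covariance $R=\rho*\rho$ is even and nonincreasing on $[0,\infty)$. After a diffusive change of units, it is supported in $[-1,1]$.

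## 2 Reduction to subsequential limits

### 2.1 Comparison principles

Subtracting the solution of the linear equation turns (1.1) into a random PDE with a Lipschitz nonlinearity. It therefore has a unique solution $S_{s,t}\varphi$ for continuous $\varphi$ of linear growth.

The difference $w$ of two solutions satisfies $\partial_tw=\frac12w''+bw'$ with $|b|\le L$. Thus $w(t,x)=\mathsf Ew(s,X_s)$ for a backward diffusion $X$ with drift $b$. It follows that $S$ is monotone and commutes with constants. Since $X_s$ is stochastically increasing in $x$,
$$\varphi_1-\varphi_2\text{ nondecreasing}\ \Longrightarrow\ S\varphi_1-S\varphi_2\text{ nondecreasing}.\tag{2.1}$$

An average of solutions is a supersolution, so $S_{s,t}\varphi(x)$ is convex in $(\varphi,W)$. The *walk* of a solution is the backward diffusion with drift $H'(u)$. For the walk of $S\varphi$ from $(t,x)$,
$$S_{s,t}(\varphi+w)(x)\ge S_{s,t}\varphi(x)+\mathsf Ew(X_s).\tag{2.2}$$

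For deterministic $\alpha$, the field $W(s,z+\alpha(s))$ is again a white noise. In particular, adding $ap$ to $H$ has the same effect in law as the shear $x\mapsto x+at$.

**Lemma 2.1.** *There is $C_0$ with the following property. Let $1\le A\le T$ and $\gamma=\min_{|p|\le A}H''(p)$. Suppose $h,h_1,h_2$ solve (1.1) in $[0,T]\times[-C_0T,C_0T]$ with gradients at most $A$, and $h\le h_1\vee h_2$ at time $0$. Then for $|x|\le T$,*
$$h\le\gamma^{-1}\log(e^{\gamma h_1}+e^{\gamma h_2})+Ce^{-T}.$$
*If $h\le h_1$ at time $0$, then $h\le h_1+Ce^{-T}$ there.*

*Proof.* Let $g$ be the logarithmic term and $\vartheta=e^{\gamma(h_1-g)}$. Then $\partial_tg-\frac12g''-H(g')-\xi$ equals
$$\vartheta H(u_1)+(1-\vartheta)H(u_2)-H\big(\vartheta u_1+(1-\vartheta)u_2\big)-\tfrac\gamma2\vartheta(1-\vartheta)(u_1-u_2)^2\ge0.$$
So $g$ is a supersolution. Local averages of $h-h_i$ change at rate $O(A)$, so $h-g\lesssim AT$ on the sides of the box. For large $C_0$, a diffusion with drift at most $L$ reaches the sides with probability at most $e^{-2T}$. The second claim is proved in the same way. ∎

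### 2.2 Three theorems

Fix a regular $\theta$. Translating $H$ and subtracting an affine function, we may assume $\theta=v(0)=v'(0)=0$. Measure time in units of $N$, space in units of $\ell=(2\lambda N)^{2/3}$, and height in units of $\ell^{1/2}$. The velocity at slope $b$ is then $b^2/4+o(1)$. Write $S^N$ for the rescaled solution operator.

We work with rational times. Any countable subfield of $\mathbb R$ would serve, so prescribed times can be included.

**Theorem 2.2.** *Every sequence $N\to\infty$ has a subsequence along which $S^N$ converges in law to a family of continuous random kernels $M_{s,t}(x,y)$, in the following sense.*

**(M1)** *If $\varphi_N\to\varphi$ locally uniformly with a uniform linear bound, then*
$$S^N_{s,t}\varphi_N\to M_{s,t}\varphi:=\max_x[\varphi(x)+M_{s,t}(x,\cdot)].$$
*Disjoint slabs are independent, the law of $M$ is translation invariant, and $M_{s,t}(x,y)=\max_z[M_{s,r}(x,z)+M_{r,t}(z,y)]$.*

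**(M2)** *For $y<y'$, the function $M_{s,t}(\cdot,y')-M_{s,t}(\cdot,y)$ is nondecreasing.*

**(M3)** *$|M_{0,1}(x,y)+(x-y)^2|\le\Xi\langle x,y\rangle$, where $\Xi\ge1$ has bounded moments.*

**(M4)** *Let $M,M'$ be joint limits for two noises that agree on $[0,1]\times I$, where $I$ is an interval. For $x,y\in I$,*
$$M_{0,1}(x,y)\le\max\{M'_{0,1}(x,y),\ -\tfrac12\operatorname{dist}(x,\partial I)^2+\Xi\langle x,y\rangle\},$$
*where $\Xi$ depends on the first noise only.*

**(M5)** *For rational $b$, solutions of slope $b$ started in the distant past converge, modulo a constant, to a process $h^b_t=M_{s,t}h^b_s$. Its increments are stationary in space and time and independent of later slabs. Its mean growth rate is $b^2/4$.*

*The constants do not depend on the subsequence.*

The family of limits is closed under KPZ scaling. Hence (M3) and (M4) have versions for a slab of any thickness $\tau$, centered at any point. In these versions lengths are measured in units of $\tau^{2/3}$ and heights in units of $\tau^{1/3}$.

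**Theorem 2.3.** *For each limit there is a constant $\chi\in[c,C]$ such that every $h^b_t$ has the increments of a Brownian motion with variance $\chi$ and drift $b$.*

**Theorem 2.4.** *For such a limit, $M_{s,t}(x,y)$ has the law of $a\mathcal L(x/\sqrt a,s;y/\sqrt a,t)$, where $a=(\chi/2)^{2/3}$.*

### 2.3 Proof of Theorem 1.3

Take a subsequence as in Theorem 2.2. By Proposition 3.4 below, $\ell^{-1/2}U_0(Nt,0)$ has bounded moments. Theorem 2.4 therefore gives
$$\sigma_N/\ell^{1/2}\to a,\qquad L_N/\ell\to\sqrt a,\qquad\sigma_{Nt}/\sigma_N\to t^{1/3}.$$
By (M1), the $F_N^\varphi$ converge jointly to the stated limit, which does not involve $a$. Every sequence has such a subsequence, and $a$ stays between two positive constants. ∎

## 3 The translation identity and a priori bounds

In this section $h$ starts from $px$ at a time $t_0$, and we use the original units.

### 3.1 The meeting kernel

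Let $X,Y$ be conditionally independent walks of $h$ from $(t,x)$ and $(t,y)$. For $\alpha:\mathbb R\to[0,1]$, define the antisymmetric kernel
$$K_t^\alpha(x,y)=-\mathsf E\int_{t_0}^t\alpha(s)R'(Y_s-X_s)\,ds,\qquad K_t=K_t^1.$$
Let $\pi_t^\sigma(x,y)$ be the $\mathsf P$-probability that the walks do not meet during $[t-\sigma,t]$. Write $\pi^\infty=\pi^{t-t_0-1}$.

**Lemma 3.1.** *Let $x<y$.*

(a) *$0\le K^\alpha\le K\lesssim1\wedge(y-x)$. The part of $K$ coming from $[s,t]$ is $\lesssim\mathsf P(Y_s-X_s\le2)$.*

(b) *If $y-x\ge1$, then $K\gtrsim1-\pi^\infty$. If $\alpha=0$ before $t-\sigma$, then $K-K^\alpha\gtrsim\pi^{2\sigma}-\pi^\infty-Ce^{-c\sigma}$.*

(c) *$\pi^\sigma$ increases with the interval $[x,y]$ and satisfies the triangle inequality. It bounds the total variation distance between $X_{t-\sigma}$ and $Y_{t-\sigma}$.*

(d) *$\mathbb E\pi^\sigma(x,y)\to0$ as $\sigma\to\infty$, uniformly for bounded $y-x$.*

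*Proof.* After their first meeting the walks are exchangeable. Since $R'$ is odd, the integral may be stopped at that time. Before it, $-R'(Y-X)\ge0$.

The drifts are bounded, which has three consequences. Walks within distance $1$ meet in unit time with probability at least $c$. Walks at distance $1$ collect at least $c$ in expectation in unit time. Walks at distance $d$ avoid each other for a time $r\le1$ with probability $O(d/\sqrt r)$. These facts and the strong Markov property give (a) and (b). For (c), let the walks coalesce when they meet.

For (d), translation invariance and exchangeability give
$$\mathbb E\mathsf E[Y_s-X_s;\ \text{no meeting in }[s,t]]=y-x.$$
The expected time spent within distance $A$ before meeting is at most $C(A)$. Hence $\mathbb E\pi^\sigma\le(y-x)/A+C(A)/\sigma$. ∎

**Proposition 3.2.** *Let $\Phi$ be a Lipschitz function of $h(t,x_1),\dots,h(t,x_n)$. Then*
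$$\mathbb E[\Phi\cdot(u(t,y)-p)]=\sum_i\mathbb E[\partial_i\Phi\,K_t(y,x_i)].\tag{3.1}$$
*For $\sigma\le t-t_0$, let $\alpha(s)=(1-(t-s)/\sigma)_+$ and $\bar u(y)=\sigma^{-1}\mathsf E\int_{t-\sigma}^tu(s,Y_s)\,ds$. Conditionally on the noise before $t-\sigma$,*
$$\mathbb E[\Phi\cdot(u(t,y)-\bar u(y))]=\sum_i\mathbb E[\partial_i\Phi\,K^\alpha_t(y,x_i)].\tag{3.2}$$

*Proof.* Linearizing (1.1) gives the Malliavin derivative $D_{s,z}h(t,x)=\mathsf E\rho(X_s-z)$.

Let $G=h(t,y)$, and let $G_\varepsilon$ be the same functional of $W(s,z+\varepsilon\alpha(s))$. If $\alpha\equiv1$, then $G_\varepsilon=h(t,y+\varepsilon)-p\varepsilon$. For the second choice of $\alpha$, $G_\varepsilon$ is the value at $y+\varepsilon$ of the solution with nonlinearity $H(u)-\varepsilon\alpha'(s)u$. The derivative $\dot G$ at $\varepsilon=0$ is therefore $u-p$ or $u-\bar u$. It exists in $L^2$, because the difference quotients are averages of $u$ along diffusions with bounded drift.

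The translations form an orthogonal group with generator $\alpha\partial_z$. On each Wiener chaos they act by tensor powers, so
$$\mathbb E[\Phi\dot G]=-\mathbb E\iint D_{s,z}\Phi\;\alpha(s)\,\partial_zD_{s,z}G\,dz\,ds.$$
This extends from finite chaos to our $\Phi$ by density. Finally,
$$-\int\rho(X-z)\,\partial_z[\rho(Y-z)]\,dz=R'(Y-X).$$
In the second case $\Phi$ may be multiplied by a bounded function of the earlier noise, which is not moved. ∎

**Corollary 3.3.** *Uniformly in $p$ and $t$, the increment $B=h(t,y)-h(t,x)-p(y-x)$ satisfies $\mathbb Ee^{kB}\le e^{Ck^2|y-x|}$. The supremum of $|u-p|$ over a unit square has Gaussian tails.*

*Proof.* Integrating (3.1) gives
$$\mathbb E[B\Phi(B)]=\mathbb E\Big[\Phi'(B)\int_x^y\big(K(x,z)+K(z,y)\big)dz\Big].\tag{3.3}$$
The integral lies between $0$ and $C\min(|y-x|,|y-x|^2)$. Truncated exponentials $\Phi$ give the first claim, and also Gaussian tails for $u(t,x)-p$. Duhamel's formula over a unit time gives Hölder bounds for $u$ in the sub-Gaussian norm. Chaining then bounds the supremum. ∎

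By (2.1), a solution with Lipschitz data has gradient at most $t^\varepsilon$ on regions of size polynomial in $t$, outside a negligible event. For such solutions Lemma 2.1 holds with $\gamma^{-1}\lesssim t^{q\varepsilon}$.

### 3.2 Height fluctuations

The function $\phi_t(p)=\mathbb EU_p(t,0)$ is convex and $Lt$-Lipschitz. By Jensen's inequality in the initial data, it is superadditive in $t$. Thus $v=\lim\phi_t/t$ exists and is convex, and $\phi_t\le tv$.

**Proposition 3.4.** *Let $t\ge1$ and let $p$ lie in a compact set. Then $\|U_p(t,0)-tv(p)\|_n\lesssim\sqrt t$.*

*Suppose also that $\beta$ is a subgradient of $v$ at $p$, and that*
$$v(p')-v(p)-\beta(p'-p)\le\Lambda\big((p'-p)^2+t^{-2/3}\big)\quad\text{for }|p'-p|\le4.\tag{3.4}$$
*Then for all $T\ge0$,*
$$\|U_p(T+t,x-\beta t)-U_p(T,x)-(v(p)-p\beta)t\|_n\le C_{n,\Lambda}t^{1/3}.\tag{3.5}$$

*Proof.* Let $n$ be even and $s(p)=\|U_p(t,0)-\phi_t(p)\|_n$. Gaussian concentration gives $s\lesssim\sqrt t$. For $t^{-1/2}\le\delta\le t^{-1/3}$, put
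$$\Theta=s(p-\delta)+s(p)+s(p+\delta)+t\Delta_{2\delta}v(p)+\delta^{-1}.$$

*Step 1: the mean.* By Corollary 3.3 and chaining,
$$U_p(T,x)\le U_p(T,x_0)+p(x-x_0)+\delta|x-x_0|+Z,\qquad\|Z\|_n\lesssim\delta^{-1}.\tag{3.6}$$
The right side is a maximum of two lines. Evolve it for time $t$ using Lemma 2.1, with $x_0$ chosen so that the two evolved lines have the same mean at $0$. This gives
$$\phi_{T+t}(p)-\phi_T(p)\le\tfrac12\big(\phi_t(p+\delta)+\phi_t(p-\delta)\big)+C\Theta.$$
Averaging over $T$ replaces the left side by $tv(p)$. Add the two convexity inequalities $\phi_t(p)\ge2\phi_t(p\pm\delta)-tv(p\pm2\delta)$. We obtain
$$0\le tv(p)-\phi_t(p)\lesssim\Theta.$$
The choice $\delta=t^{-1/2}$ proves the first claim.

*Step 2: the walk.* Let $X$ start from $(t,0)$. By (2.2) and Lemma 2.1, outside a negligible event,
$$\delta\,\mathsf E(X_0-y)_+\le\gamma^{-1}\log\big(1+e^{\gamma(U_{p+\delta}(t,0)-U_p(t,0)-\delta y)}\big)+Ce^{-t}.$$
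By Step 1, the positive part of $U_{p+\delta}(t,0)-U_p(t,0)-\delta\beta t$ has $L^n$ norm $\lesssim\Theta$. Also $\gamma\Theta\gtrsim1$. Take $y=\beta t+r\Theta/2\delta$, and argue symmetrically on the left. We get
$$\mathbb E\mathsf P(|X_0-\beta t|>r\Theta/\delta)\lesssim r^{-n}.\tag{3.7}$$
For $r\ge t$ this follows directly from the bounded drift.

*Step 3: the variance.* Let $G=U_p(t,0)-\phi_t(p)$. Integrate (3.1) over $y\in[0,y_0]$ and let $y_0\to\infty$. Distant heights decorrelate, so
$$\mathbb EG^n=(n-1)\,\mathbb E\Big[G^{n-2}\int_0^\infty K(0,y)\,dy\Big].$$
By Lemma 3.1(a) and (3.7), $\|K(0,y)\|_{n/2}\lesssim1\wedge(\Theta/\delta y)^2$. Hölder's inequality gives $s(p)^2\lesssim\Theta/\delta$.

*Step 4: closing the estimate.* Steps 1–3 did not use (3.4). Take $\delta=t^{-1/3}$ and $s_j=\delta s(p+j\delta)$. By (3.4),
$$s_j^2\lesssim s_{j-1}+s_j+s_{j+1}+(1+\Lambda)(1+j^2),\qquad|j|\le1/\delta.$$
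At the ends of this range, $s_j\lesssim t^{1/6}\lesssim|j|$. Looking at the maximum of $s_j/(1+|j|)$, we find $s_j\lesssim1+|j|$. Hence $\Theta\lesssim t^{1/3}$.

The upper bound in (3.5) now follows from (3.6) with $x_0=x$. For the lower bound, apply (2.2) to the line $px$ started at time $T$, with $w(x)=U_p(T,x)-px$. The walk is independent of $w$, so (3.7) and Corollary 3.3 bound the error by $t^{1/3}$. ∎

### 3.3 Shear and the proof of Theorem 1.2

For the walk from $(t,x)$ and $T\le t-t_0$, put
$$\Gamma=\mathsf E\int_{t-T}^t(1+|u(s,X_s)|)^q\,ds.$$
Let $h^a$ start from $h(t-T,\cdot)+w$ with nonlinearity $H(u)+au$. Here $w$ is linear with bounded slope, and $|a|\le T^{-1/10}$. We claim that
$$h^a(t,x)-h(t,x)\ge\mathsf Ew(X_{t-T})+a\,\mathsf E\int_{t-T}^tu(s,X_s)\,ds-Ca^2\Gamma,\tag{3.8}$$
up to an error with negligible moments.

Indeed,
$$H(u+z)-H(u)-H'(u)z\gtrsim(1+|u|)^{-q}\min(z^2,|z|).$$
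Adding $az$ to the left side leaves at least $-Ca^2(1+|u|)^q$, provided $|a|\le c(1+|u|)^{-q}$. This proviso fails along the walk with negligible probability. Where it fails we use the bound $-|az|$, and $z=\partial_x(h^a-h)$ has polynomially bounded moments by the interior gradient estimate. The Feynman–Kac formula gives (3.8).

Take $t_0=0$, $t=T=\delta^{-10}$, and $(w,a)=\pm(\delta x,\,-c\delta T/\mathbb E\Gamma)$. By shear invariance, $\mathbb Eh^a(T,0)=\phi_T(p\pm\delta)+a(p\pm\delta)T$. Add the two inequalities and use Proposition 3.4:
$$\Delta_\delta v(p)\ge c\,\delta^2\,T/\mathbb E\Gamma-C\delta^5.\tag{3.9}$$
Corollary 3.3 gives $\mathbb E\Gamma\lesssim T^{1.01}$. So for small $\delta$, locally uniformly in $p$,
$$\Delta_\delta v(p)\ge\delta^3.\tag{3.10}$$
Appendix A uses (3.10) to prove the following.

**Lemma 3.5.** *For $p$ in a compact set, outside an event of negligible probability, $\Gamma\lesssim T$ for all starting points $|x|\le T^2$.*

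Now (3.9) gives $\Delta_\delta v\gtrsim\delta^2$, which proves Theorem 1.2. ∎

## 4 Proof of Theorem 2.2

We return to the rescaled units.

**Linear data.** At the microscopic slope $b\ell^{-1/2}$ and times $O(N)$, condition (3.4) holds for large $N$, with $\Lambda$ independent of $b$. This follows from the regularity of $\theta$ and the convexity of $v$. By (3.5), Corollary 3.3 and Kolmogorov's criterion, the solutions with linear data are tight in space and time. Their limits, still denoted by $U_b$, satisfy
$$|U_b(t,x)-bx-b^2t/4|\le\Xi\langle b,x\rangle\qquad(b\in\mathbb Z,\ 0\le t\le1).\tag{4.1}$$
Here $\Xi$ has bounded moments, by stationarity and a union bound. We enlarge $\Xi$ when needed.

**The kernel.** For Lipschitz $\varphi$, (2.1) traps the increments of $S^N\varphi$ between those of two solutions with linear data. Lemma 2.1 gives
$$S^N(\varphi_1\vee\varphi_2)=S^N\varphi_1\vee S^N\varphi_2+o(1).$$
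The function $\varphi$ lies below a maximum of two lines, and $0\le\max(\varphi+C_d,\ x-d,\ -x-d)$ for each $d$. Taking $d$ large, we see that $S^N\varphi$ is tight. Pass to a joint limit $S$ over rational piecewise linear data.

Let $T^A(x,\cdot)=S(-A|\cdot-x|)$ and $M=\inf_AT^A$. This kernel is upper semicontinuous. Since $T^A(x,y)\le U_b(1,y)-bx$ for $|b|\le A$, the choice $b\approx2(x-y)$ gives the upper bound in (M3).

A function of linear growth lies below the maximum of finitely many tents and two steep lines shifted far down. As $S$ preserves finite maxima, $S\varphi=M\varphi$. Monotonicity extends the convergence to the sequences in (M1). The composition rule follows from the flow property by letting $A\to\infty$. Applying (2.1) to two tents gives (M2).

**The lower bound in (M3).** Fix $x$ and $y_0=y$, and let $t_k=2^{-k}$. Given $y_k$, choose $b\in t_{k+1}^{-1/3}\mathbb Z$ nearest to $2(x-y_k)/t_k$. Let $y_{k+1}$ maximize $bz+M_{t_{k+1},t_k}(z,y_k)$. By (4.1) and the upper bound, both scaled to this slab,
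$$M_{t_{k+1},t_k}(y_{k+1},y_k)\ge-\frac{(y_k-y_{k+1})^2}{t_{k+1}}-e_k,\qquad\frac{(y_{k+1}-\frac{x+y_k}2)^2}{t_{k+1}}\le e_k.$$
By induction on $k$, the errors satisfy $e_k\le\Xi2^{-k/5}\langle x,y\rangle$. The parallelogram law then gives
$$\frac{(y_k-y_{k+1})^2}{t_{k+1}}+\frac{(y_{k+1}-x)^2}{t_{k+1}}\le\frac{(y_k-x)^2}{t_k}+2e_k.$$
Summing over $k$, we get $y_k\to x$ and $M_{t_k,1}(y_k,y)\ge-(x-y)^2-C\Xi\langle x,y\rangle$. For flat data on $[0,t_k]$, the maximizer from $y_k$ also tends to $x$. Hence $\liminf_kT^A_{0,t_k}(x,y_k)\ge0$ for every $A$. This proves (M3).

Replace a thin slab at each end by its parabola. By (M3), this approximates $M$ locally uniformly by continuous kernels, so $M$ is continuous. By Dini's theorem, $M$ is the locally uniform limit of tent solutions $M^N$ whose slope tends to infinity slowly. Each $M^N(x,y)$ is convex in the noise.

**Locality.** By (4.1), on $[0,1]\times\partial I$ a steep tent solution from $x$ lies below
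$$g=U_0-\tfrac12\operatorname{dist}(x,\partial I)^2+\Xi\langle x,0\rangle.$$
Inside $I$, the two tent solutions and $g$ solve the same equation. Comparison with the supersolution of Lemma 2.1 gives (M4). Half-lines follow by exhaustion.

**Stationary solutions.** Start slope $b$ at an independent uniform time in $[-2T_N,-T_N]$. Let $T_N\to\infty$ so fast that the mean growth rate converges and $\mathbb E\pi^\infty\to0$ on compact sets. Lemma 3.1(d) allows this. Then (3.5) and Corollary 3.3 give (M5). ∎

We record two consequences.

**Lemma 4.1.** *Let $O$ be open. On the event that all maximizers of $h^b_s+M_{s,t}(\cdot,x)$ lie in $O$, the walk from $(t,x)$ satisfies $\mathsf P(X_s\notin O)\to0$.*

*Proof.* Let $w$ be a small positive constant outside $O$ and zero near the maximizers. Adding $w$ does not change the limiting maximum. Apply (2.2). ∎

**Lemma 4.2.** *If $|\varphi(x)-\varphi(0)|\le A(1+|x|)^{3/2}$ with $A\ge1$, then each increment of $M_{0,1}\varphi-U_0(1,\cdot)$ on $[-\delta,\delta]$ has $L^4$ norm $\lesssim A^C\delta^{0.51}$.*

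*Proof.* Take $b\approx\delta^{-1/4}$. By (M3), the maximizers for $\varphi$ and for $0$ lie between those for the slopes $\pm b$, except with probability $O(A^C\delta^{10})$. By (M2), the increment is then bounded in absolute value by that of $U_b-U_{-b}$. The latter is nonnegative, has mean $O(\delta^{3/4})$, and has all $L^n$ norms $O(\delta^{1/2})$. Interpolate. ∎

## 5 Planting and the proof of Theorem 2.3

Write $h=h^0$. Let $K_t(I,J)$ and $\operatorname{osc}_t(I,J)$ be the average and the oscillation of $K_t$ on $I\times J$. Along a further subsequence, the bounded variables $K,K^\alpha,\pi^\sigma,\operatorname{osc}$ with rational parameters converge jointly in law with $(M,h)$. We keep the same letters for their limits.

A hat denotes conditional expectation given $(M,h)$. By independence, a hatted variable at time $t$ does not depend on the slabs after $t$.

**Theorem 5.1.** *There is a constant $\kappa$ such that $\hat K_0(x_1,x_2)=\kappa$ almost surely, for all rational $x_1<x_2$.*

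We will apply Proposition 3.2 to functionals built from maxima of the profile. For these, $\sum_i|\partial_i\Phi|$ is at most the local Lipschitz constant in the supremum norm. The resulting inequalities are first proved for finite maxima and finite $N$, and then passed to the limit.

### 5.1 Planting two peaks

**Lemma 5.2.** $\mathbb P(M_{0,1}(0,0)\ge2)\ge c$.

*Proof.* By (3.3) and Lemma 3.1(b), $\operatorname{Var}(h_1(\delta)-h_1(0))\gtrsim\delta$. Lemma 4.2 with a fixed small $\delta$ gives $\operatorname{Var}U_0(1,0)\ge c$. Hence $Y=\max_{|x|\le C}M_{0,1}(x,0)$ has variance at least $c$ when $C$ is large.

Ehrhard's inequality [Bog] implies that a convex function of a Gaussian field has the law of $T(\mathcal N)$, with $T$ convex and nondecreasing and $\mathcal N$ standard normal. This property passes to the limit $Y$. The variance and moment bounds force $T(x)\ge cx-C$ for $x\ge C$. Thus $\mathbb P(Y\ge A)\ge c(A)$ for every $A$. Compose with the independent slab $[-1,0]$ and rescale. ∎

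Given continuous $f,g,h$, write $F[h]=\max(f+h)$ and $G[h]=\max(g+h)$. The *deficits* of a point $x$ are $F[h]-(f+h)(x)$ and $G[h]-(g+h)(x)$. For a center $z$ and a thickness $\tau$, let $\mathcal V$ be the sum of the following three terms:

1. the largest deficit on $[z-1,z+1]$;
2. $\sup_x|h(x)-h(z)|/(1+|x-z|)^{3/2}$;
3. $-\log\mathbb E\exp\{-(F[M_{0,\tau}h]-F[h])_+-(G[M_{0,\tau}h]-G[h])_+\}$.

The functional $\mathcal V$ is Lipschitz in $h$ for the supremum norm.

**Lemma 5.3 (Planting).** *Given $A\ge1$ and $0<\eta<\delta<\frac14$, there are $\tau<\frac12$ and $c_*>0$ with the following property. Let $I=(-\eta,0)$ and $J=(\delta,\delta+\eta)$. Suppose $D=g-f$ is nondecreasing and $\mathcal V\le A$ for some $z\in[0,\delta]$.*

*Then with probability at least $c_*(D(\delta)-D(0))$, every maximizer of $h(x)+M_{0,\tau}(x,y)+f(y)$ has $x\in I$, and every maximizer with $g$ in place of $f$ has $x\in J$.*

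The bound must be linear in $D(\delta)-D(0)$, because we have no lower bound on this difference.

*Proof.* Normalize $F[h]=G[h]=0$. Since $D(\delta)-D(0)\le2A$, it suffices to prove the bound with $\mu=1\wedge(D(\delta)-D(0))$.

Let $F_I$ and $F_J$ be the maxima of $h+M+f$ over $I^2$ and $J^2$. Let $O$ be the maximum of $h+M+f\vee g$ over all other pairs. The conclusion holds on the event
$$O\le A+2,\qquad F_I\ge2A+4,\qquad0<F_I-F_J<\mu.\tag{5.1}$$
Indeed, the corresponding maxima for $g$ satisfy $G_I\le F_I+D(0)<F_J+D(\delta)\le G_J$, and $|D(0)|\le A$.

*Step 1: boosted noises.* Let $r$ be small. Use $n=\lceil r^{-1.2}\rceil$ steps of duration $r^3$, so that $\tau=nr^3$. Let $I_0,J_0$ be the middle fifths of $I,J$, with centers $x_I,x_J$.

Call a step *boosted in $I_0$* if, given its noise in $I_0$, the conditional probability of $M^N(x_I,x_I)\ge r$ is at least $1-r^{10}$. By Lemma 5.2, $M(x_I,x_I)\ge2r$ has probability at least $c$. By (M4), resampling outside $I_0$ destroys this event with negligible probability. So a boost has probability at least $c/2$. Define boosts in $J_0$ likewise.

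Couple four noises as follows, always replacing by independent samples.

- $W^0$ is unconditioned.
- $W^1$ is $W^0$ boosted in $I_0$ during the first $n_1=\lceil(3A+10)/r\rceil$ steps.
- $W^2$ is $W^1$ boosted in $J_0$ during all steps.
- $W^3$ is $W^1$ with the noise in $J_0$ resampled.

In a single step, each of these has bounded density with respect to white noise. Let $N\to\infty$ and then $r\to0$. With probability $1-o(1)$, all steps of all four noises have $\Xi\le r^{-0.01}$. In particular they satisfy
$$|M(x,y)+(x-y)^2/r^3|\le r^{0.9}\langle x,y\rangle.$$

*Step 2: their effect.* Each maximum above is a maximum over sequences of $n+1$ points. Near the origin, a sequence of range $d$ loses at least $d^2/\tau\approx d^2r^{-1.8}$. It gains $O(r^{-0.3}\langle d,0\rangle)$ from the errors, and $O(A(1+d)^{3/2})$ from the data.

So a sequence that meets the middle three fifths of a window and also visits its complement has very negative value. Now consider a sequence that avoids these middle parts. By (M4), either it has the same value for all four noises, or a step starting at distance $d\ge\eta/5$ from $I_0\cup J_0$ loses $cd^2r^{-3}$. In the second case its value is again very negative. The same argument shows that $F_I$ agrees for $W^1,W^2,W^3$, and that $F_J$ agrees for $W^0,W^1$.

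By the third term of $\mathcal V$, all values for $W^0$ are at most $A+1$ with probability at least $p_0=e^{-A-1}$. Put $y=F_I(W^3)$. For small $r$, with probability at least $p_0/2$,
$$O(W^1),\ O(W^2),\ F_J(W^1)\le A+1,\qquad2A+8\le y\lesssim Ar^{-0.1},$$
$$y+1\le r^{-0.2}-A\le F_J(W^2)\le r^{-1/2}.$$
Fix such an $r$.

*Step 3: tuning the peak.* Work at large finite $N$, with $O$ restricted to a large compact set. Condition on $W^3$. This fixes $y$ and the part of $W^1$ outside $J_0$. Let $P(t)$ be the conditional probability that $W^1$ satisfies
$$F_J\le t,\qquad O\le A+2,\qquad F_I\le y+\mu/4.$$
These conditions define a convex set of pairs (noise in $J_0$, $t$). Gaussian measures are log-concave, so $\log P$ is concave.

By Step 2, on a set of conditionings of probability at least $p_0/8$, we have $y\ge2A+7$ and
$$P(y-1)\ge c_1,\qquad P(1/r)-P(y)\ge c_1,$$
where $c_1=c^np_0$. Concavity gives $(\log P)'\ge c_1r$ on $(y-1,y)$. Hence
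$$P(y-\mu/3)-P(y-2\mu/3)\ge c_1^2r\mu/3.$$
We may also require that the steps of $W^3$ obey the bounds of Step 1. Then (M4), with $W^3$ as the first noise, gives $F_I\ge y-\mu/4$ with probability tending to one as $N\to\infty$.

Thus (5.1) has probability $\gtrsim\mu$ under $W^1$, whose density is at most $c^{-n_1}$. Let $N\to\infty$ and then remove the restriction on $O$. ∎

### 5.2 Near meetings

Fix $x_1<x_2$ and a large dyadic $T$. For $s<0$, put
$$f_s=M_{s,0}(\cdot,x_1),\qquad g_s=M_{s,0}(\cdot,x_2),\qquad D_s=g_s-f_s.$$
Then $F=\max(f_s+h_s)$ and $G=\max(g_s+h_s)$ do not depend on $s$. The function $D_s$ is continuous, nondecreasing and onto $\mathbb R$.

If $y_f$ and $y_g$ are maximizers at a later time $s'$ in the composition formulas for $f_s(x)$ and $g_s(x)$, then
$$D_{s'}(y_f)\le D_s(x)\le D_{s'}(y_g).\tag{5.2}$$

Take a small dyadic $m$. From now on, measure height, space and time in units of $m$, $m^2$ and $m^3$. For $0\le\sigma\le1$ and $\tilde h=h_{s-\sigma}$, define
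$$\begin{aligned}\Delta^\sigma(s,z)={}&F[\tilde h]-\max_x[(f_s+\tilde h)(x)-(x-z)^2]\\&+G[\tilde h]-\max_x[(g_s+\tilde h)(x)-(x-z)^2]+|G[\tilde h]-F[\tilde h]-D_s(z)|,\end{aligned}$$
and $\Psi^\sigma=(1+\Delta^\sigma)^{-10}$. Thus $\Delta^0$ is of order one when both optimal paths nearly pass through $(s,z)$. For a function $\zeta(s,z)$, set
$$\nu(\zeta)=\sum_s\mathbb E\int\zeta(s,z)\,dD_s(z).$$
The sum runs over a grid of unit spacing in the original time interval $[-T,-1/T]$.

By stationarity and independence, $Q=\nu(\Psi^\sigma)$ does not depend on $\sigma$. Because of the last term of $\Delta^\sigma$, each time contributes at most $C$, deterministically. Let $Q^*<\infty$ be one plus the supremum of $Q$ over all scales $m'\ge m$ and all rational shifts of the grid.

Let $Z^\sigma$ be the largest of the following variables:

- the second term of $\mathcal V$ for $h_{s-\sigma}$;
- the variable $\Xi$ of the slab $[s-\sigma,s]$, centered at $z$;
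- the same variable, centered at the leftmost maximizer of $f_s+h_{s-\sigma}$ or of $g_s+h_{s-\sigma}$.

**Lemma 5.4.**

(a) *With $Z=Z^\sigma$, each of $\Delta^\sigma$, $F[h_s]-F[h_{s-\sigma}]$ and $G[h_s]-G[h_{s-\sigma}]$ is $\lesssim\Delta^0+Z^4$. Moreover, $\nu(\Psi^\sigma Z^n)+\nu(\Psi^0Z^n)\le C_nQ$.*

(b) *Suppose $\Delta^0(s,x)\le A$. Let $y_f,y_g$ be as in (5.2) with $s'=s+1$. Let $z'$ lie between them and satisfy $|G-F-D_{s+1}(z')|\le A$. Put $Z=Z^1(s+1,z')$. Then $\Delta^0(s+1,z')$, and the deficits at time $s$ on $[x-1,x+1]$, are $\lesssim A+Z^4$.*

*Proof.* (a) Condition on the slabs after $s$, which fixes $f_s,g_s$ and $z$. The function $\log\Psi^\sigma$ is Lipschitz in $h_{s-\sigma}$. For an increment $B$ over a length $r$, apply (3.1) to $\Psi^\sigma B^{n-1}$. Under the measure weighted by $\Psi^\sigma$, this gives
$$\|B\|_n\lesssim\sqrt r+r.\tag{5.3}$$
The slab $[s-\sigma,s]$ is independent of this weight and of the three centers. With chaining, we get $\nu(\Psi^\sigma Z^n)\lesssim Q$.

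By (M3),
$$F[h_s]\ge F[h_{s-\sigma}]-Z,\qquad h_s(x)\le h_{s-\sigma}(x)+\tfrac12(x-z)^2+CZ^4,$$
and likewise for $G$. Halving the quadratic penalties changes $\Delta^\sigma$ by at most a factor $2$. This proves the three bounds. In particular $\Psi^0\lesssim Z^{40}\Psi^\sigma$, which gives the last claim.

(b) There is a point within $\sqrt A$ of $x$ whose $F$-deficit is at most $A$, and likewise for $G$. Let $d$ be the largest distance from $z'$ to these points, their maximizers at time $s+1$, and $x\pm1,y_f,y_g$. Put $E=Z(1+d)^{3/2}$.

Within distance $d$ of $z'$, up to errors $O(E)$, the function $h_s$ is constant and $M_{s,s+1}(x,y)=-(x-y)^2$. Hence $f_{s+1}+h_s\le F+O(E)$ there. So if a point has deficit $A'$, its maximizer $y$ lies at squared distance $\lesssim A'+E$, and $(f_{s+1}+h_s)(y)\ge F-A'-O(E)$.

Apply this first to the two nearby points. It shows that the deficits on $[x-1,x+1]$ are $\lesssim A+E$. Then apply it to $x$. Since $z'$ lies between $y_f$ and $y_g$, we get $d^2\lesssim A+E$. Thus $d^2+E\lesssim A+Z^4$. Testing the maxima in $\Delta^0(s+1,z')$ at $y_f$ and $y_g$ finishes the proof. ∎

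Let $\mathcal E$ be the event that, in the original units:

- $f_{-T}+h_{-T}$ and $g_{-T}+h_{-T}$ have a common maximizer;
- every $F$-maximizer at time $-1/T$ has $G$-deficit greater than $1$.

Let $\mathcal V^\tau(s,z)$ be the value of $\mathcal V$ for $(f_s,g_s,h_{s-\tau})$.

**Lemma 5.5.** *For each $\varepsilon>0$ there is $A$ such that, for all $\tau\le\frac12$ and small $m$,*
$$\nu(\Psi^0;\ \mathcal V^\tau>A)\le\varepsilon Q^*.\tag{5.4}$$
*For the unshifted grid and every random $\psi\in[0,1]$,*
$$\nu(\psi;\ \mathcal V^\tau\le A)\ge\mathbb E[\psi1_{\mathcal E}]-\varepsilon Q^*.\tag{5.5}$$

*Proof.* If $\Delta^0\le2^{i+1}$ at scale $m$, then $\Delta^0\le2$ at scale $2^im$. The time grid splits into $8^i$ coarser grids, and $dD$ scales by $2^i$. Hence $\nu(\Delta^0\le2^{i+1})\lesssim2^{4i}Q^*$, and
$$\nu(\Psi^0;\ \Delta^0>A_1)\lesssim A_1^{-6}Q^*.$$

Next, send $(s,z)$ to the point $(s+1,z')$ with $D_{s+1}(z')=D_s(z)$. This map preserves $\nu$, apart from one boundary time. By (5.2), Lemma 5.4(b) applies to almost every $z$. Together with Lemma 5.4(a), it shows the following. Outside weight $\varepsilon Q^*/2$, a constant $A_2$ bounds $\Delta^\tau$, the first two terms of $\mathcal V^\tau$, and
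$$X=(F[h_s]-F[h_{s-\tau}])_++(G[h_s]-G[h_{s-\tau}])_+.$$
If the third term of $\mathcal V^\tau$ exceeds $A_3$, then $X\le A_2$ has conditional probability at most $e^{A_2-A_3}$. This part has weight $\lesssim A_2^{10}e^{A_2-A_3}Q$. Taking $A_3$ large proves (5.4).

On $\mathcal E$, choose an $F$-optimal sequence $(x_s)$ through the common maximizer. At the bottom $D_s(x_s)=G-F$, and at the top $D_s(x_s)<G-F-1$. So for each $c\in(G-F-1,G-F)$ there is $s$ with
$$D_{s+1}(x_{s+1})\le c<D_s(x_s).$$
Then $\Delta^0(s,x_s)\le2$. For almost every $c$, Lemma 5.4(b) gives $\Delta^0\lesssim Z^4$ at $(s+1,D_{s+1}^{-1}(c))$. The points of this kind with $Z>A_1$ have $\nu$-measure
$$\lesssim\nu(\Psi^0Z^{40};\ Z>A_1)\lesssim Q/A_1.$$
The values $c$ fill a unit interval. Thus
$$\nu(\psi;\ \Delta^0\le CA_1^4)\ge\mathbb E[\psi1_{\mathcal E}]-CQ/A_1.$$
Now (5.4), with a smaller $\varepsilon$, gives (5.5). ∎

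### 5.3 Typical pairs

Let $I,J$ be the intervals of length $\eta$ on the two sides of the cell of $\delta\mathbb Z$ that contains $z$. Write
$$\mathsf K=K_{s-\tau}(I,J),\qquad\mathsf o=\operatorname{osc}_{s-\tau}(I,J),\qquad\mathsf p=\pi^1_{s-\tau}(\inf I,\sup J).$$

**Lemma 5.6.** *Given $\varepsilon>0$, there are $\eta<\delta$, and for each $m$ a number $\kappa_m$, such that for all $\tau\le\frac12$,*
$$\nu(\Psi^\tau(\mathsf o+\mathsf p))\le\varepsilon Q,\qquad|\nu(\psi_sw\,(\mathsf K-\kappa_m))|\le\varepsilon Q.$$
*Here $\psi_s\in[0,1]$ does not depend on the slab $[s-1,s]$. The weight $w\ge0$ is a functional of $(f_s,g_s,h_{s-\tau},z)$. Both $w$ and its Lipschitz constant on the unit ball around $h_{s-\tau}$ are assumed to be at most $\Psi^\tau$.*

*Proof.* Write $\mathbb E_*=\nu(\Psi^\tau\,\cdot)/Q$ and $t=s-\tau$. Let $\sigma\le\frac12$, and let $\alpha,\bar u$ be as in Proposition 3.2.

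*Step 1: late meetings are rare.* Use (3.8) with $a=\pm\sigma^{-1/3}$, together with Lemma 3.5:
$$\sigma^{2/3}|\bar u(y)|\lesssim\sigma^{1/3}+\sum_\pm|h^{\pm a}(t,y)-h(t,y)|.$$
Here $h^{\pm a}$ are the sheared solutions of (3.8). Given the past, $h^{\pm a}(t,y)$ has the law of $h(t,y\pm\sigma^{2/3})$. So by (M3) and (5.3), the right side divided by $\sigma^{1/3}$ has bounded moments under the weight $\Psi^{\tau+\sigma}$. By Lemma 5.4(a) and stationarity, $\Psi^\tau/\Psi^{\tau+\sigma}$ also has bounded moments under that weight. Hence $\mathbb E_*\bar u^2\lesssim\sigma^{-2/3}$.

Let $B$ be the increment of $h_t$ over an interval $[x,y]$ of length $r$ near $z$. Subtract (3.2) from (3.1) with $\Phi=\Psi^\tau B$, and integrate over $[x,y]$. We get
$$\mathbb E_*\int_x^y\big[(K-K^\alpha)(x,x')+(K-K^\alpha)(x',y)\big]dx'\lesssim r^{3/2}\sigma^{-1/3}.\tag{5.6}$$
By Lemma 3.1(b) and (c),
$$\mathbb E_*\pi^{2\sigma}(x,y)\lesssim\sqrt r\,\sigma^{-1/3}.\tag{5.7}$$
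In particular, $\mathbb E_*\mathsf p\lesssim\sqrt\delta$.

*Step 2: the oscillation.* Take $\sigma=(\eta\delta)^{3/4}$ and split $K$ at time $t-2\sigma$. By Lemma 3.1(c), the older part has oscillation $\lesssim\pi^{2\sigma}(I)+\pi^{2\sigma}(J)$. By Lemmas 3.1(a) and 4.1, the newer part vanishes unless a maximizer moves by $\delta/3$. So (5.7), (M3) and (5.3) give $\mathbb E_*\mathsf o\lesssim(\eta/\delta)^{1/4}$. Fix the ratio $\eta/\delta$ small.

*Step 3: the mean.* Let $I_1=I$ and $I_3=J$, and let $I_2$ be an interval of length $\eta$ between them. Let $H_i$ and $V_i$ be the averages of $h_t$ and of its gradient over $I_i$. Put
$$\mathcal Q=\tfrac12\big[(H_3-H_1)V_2+(H_2-H_1)V_3+(H_3-H_2)V_1\big].$$
Write $K_{ij}=K^\alpha(I_i,I_j)$. In (3.2), the three products give $K_{12}+K_{23}$, $K_{13}-K_{23}$ and $K_{13}-K_{12}$. These sum to $2K_{13}$.

Apply (3.2) with the extra factor $\psi_sw$. The errors come from $\bar u$, from the derivative of $w$, and from (5.6). For fixed $\sigma$,
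$$|\nu(\psi_sw\,(\mathsf K-\mathcal Q))|\le C(\eta/\delta,\sigma)\sqrt\delta\,Q.$$
By Lemma 4.2, as $\delta\to0$ we may replace $\mathcal Q$ by its value $\mathcal Q^\flat$ for the flat solution started at $t-\sigma$. Set $\kappa_m=\mathbb E\mathcal Q^\flat$.

It remains to decouple $w$ from $\mathcal Q^\flat$. In the slab $[t-\sigma,t]$, consider the strip $|x-z|\le\sqrt\sigma$. By (M3) and (M4), the following hold outside weight $O(\sigma)Q$.

- Resampling inside the strip changes $h_t$ by at most $\sigma^{1/4}$ in the supremum norm.
- Resampling outside the strip does not change $\mathcal Q^\flat$.

The two resampled slabs are independent. Hence
$$|\nu(\psi_sw\,(\mathcal Q^\flat-\kappa_m))|\le C(\eta/\delta)\,\sigma^{1/4}Q.$$
Choose $\sigma$ small, and then $\delta$ small. ∎

### 5.4 Proofs of Theorems 5.1 and 2.3

*Proof of Theorem 5.1.* Write $k=\hat K_0(x_1,x_2)$.

The proof of (5.7) also applies with weight $1$. After scaling, it shows that the walks from $x_1$ and $x_2$ meet by time $-T$ with probability tending to one. By Lemmas 3.1(c) and 4.1, they do not meet when the two sets of maximizers are disjoint. Together with (M3), this gives $\mathbb P(\mathcal E)\to1$ as $T\to\infty$.

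Given $\varepsilon$, choose $A$ by Lemma 5.5 and set
$$w=1\wedge(A+1-\mathcal V^\tau)_+.$$
Since $\Delta^\tau\lesssim\mathcal V^\tau$, the weight $cA^{-10}w$ is admissible in Lemma 5.6. Choose $\eta,\delta$ so that
$$\nu(w(\hat{\mathsf o}+\hat{\mathsf p}))\le\varepsilon Q,\qquad|\nu(\psi_sw(\hat{\mathsf K}-\kappa_m))|\le\varepsilon Q.\tag{5.8}$$
Then choose $\tau$ and $c_*$ by Lemma 5.3, applied with $A+1$. None of $A,\eta,\delta,\tau,c_*$ depends on $m$.

For a time $s$ and a cell, let $P$ be the event that at time $s-\tau$ all $F$-maximizers lie in $I$ and all $G$-maximizers lie in $J$. These events have three properties.

(i) Let $\zeta\ge0$ be indexed by $s$ and the cell, and suppose it does not depend on the slab $[s-\tau,s]$. Lemma 5.3 gives
$$c_*\nu(w\zeta)\le\sum_{s,\,\rm cells}\mathbb E[1_P\zeta].$$

(ii) On $P$ we have $|k-\hat{\mathsf K}|\le\hat{\mathsf o}$. Indeed, by Lemma 4.1 the walks pass through $I$ and $J$, and by Lemma 3.1(a) they have collected nothing until then.

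(iii) The events $P\cap\{\hat{\mathsf p}<\frac12\}$ are disjoint. For equal times this is clear. If $P$ also occurs at a time $s'\le s-1$, then the walks have not met by $s'-\tau$, so $\hat{\mathsf p}=1$.

*The total mass is bounded.* By (i), (iii) and (5.8), $\nu(w)\le c_*^{-1}+2\varepsilon Q$. With (5.4), this gives $Q\le c_*^{-1}+3\varepsilon Q^*$ at all small scales. Taking $\varepsilon=1/6$, we conclude that $Q^*\le C_T$ uniformly in $m$.

*The kernel is constant.* Suppose $\mathbb P(k\ge\kappa_1)=3p_0>0$. Fix $T$ with $\mathbb P(\mathcal E^c)\le p_0$, and take $\varepsilon$ small. Choose a Lipschitz function $\psi\in[0,1]$ of finitely many values of $M$ and $h$ at dyadic times, with
$$\mathbb E|\psi-1_{\{k\ge\kappa_1\}}|\le\varepsilon c_*.$$
Now let $m\to0$. Let $\psi_s$ be $\psi$ recomputed with the slab $[s-1,s]$ resampled. By (M3), $\max_s|\psi-\psi_s|\le m^{1/2}$ outside a negligible event. Hence (5.5) gives $\nu(\psi_sw)\ge p_0$.

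Let $\mathcal B=\{\hat{\mathsf K}+\hat{\mathsf o}<\kappa_1,\ \hat{\mathsf p}<\frac12\}$. By (ii) and (iii), the events $P\cap\mathcal B$ are disjoint subsets of $\{k<\kappa_1\}$. So (i) gives
$$c_*\nu(\psi_sw1_{\mathcal B})\le\mathbb E[\psi;\ k<\kappa_1]+o(1)\le2\varepsilon c_*.$$
With the first bound in (5.8), we get
$$\nu(\psi_sw\hat{\mathsf K})\ge\kappa_1\nu(\psi_sw)-C_T\varepsilon.$$
The second bound in (5.8) then gives $\kappa_m\ge\kappa_1-C_T\varepsilon/p_0$ for all small $m$.

In the same way, $\mathbb P(k\le\kappa_2)>0$ implies $\kappa_m\le\kappa_2+O(\varepsilon)$. The number $\kappa_m$ does not depend on $x_1,x_2$. So $\kappa_1\le\kappa_2$, even when the two hypotheses concern different pairs. ∎

*Proof of Theorem 2.3.* By Lemma 3.1, $\kappa\in[c,C]$. Step 2 of Lemma 5.6, with weight $1$, extends Theorem 5.1 from rational points to averages over intervals. So (3.1) becomes
$$\mathbb E[\Phi\cdot(h_0(y)-h_0(x))]=\kappa\sum_i\mathbb E[\partial_i\Phi]\int_x^y\operatorname{sgn}(x_i-z)\,dz.$$
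Take $\Phi$ to be a complex exponential of increments. The result is the differential equation for the characteristic function of Brownian motion with variance $\chi=2\kappa$.

For drift $b$, repeat the argument in the coordinate $x+bt/2$, with $U_b$ as the flat solution. All estimates used hold in that frame. By Lemma 4.2, the small-scale variance does not depend on $b$. ∎

## 6 Proof of Theorem 2.4

Rescale so that $\chi=2$. Let $B$ be Brownian motion with variance $2$. Let $\mu$ be the measure of $h=a+B$, where $a$ has Lebesgue measure. We use the following facts about $\mathcal L$.

- It satisfies (M3) [DOV]. It is a limit of last-passage percolation with independent weights [DV], so its restrictions to separated strips agree with independent copies unless a geodesic leaves its strip.
- It preserves Brownian motion with drift $b$, with mean growth rate $b^2/4$. This follows from the convergence of stationary TASEP [MQR].
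- On a compact interval, the increments of $\mathcal L(0,0;\cdot,1)$ have bounded density with respect to those of $B$ [Dau].
- A family of kernels is the directed landscape if it has independent increments, satisfies the reverse triangle inequality, and has the multi-time marginals of $\mathcal L$ from each single point [DZ, Theorem 1.1].

Reversing time in stationary TASEP changes the sign of its height. In the limit, $(h,\mathcal L_\varepsilon h)$ and $(-\mathcal L_\varepsilon(-h),h)$ therefore have the same measure under $\mu$. The kernel $\mathcal L_\varepsilon$ has the law of its transpose, so
$$\int\mathbb P(h\ge g,\ \mathcal L_\varepsilon h\le f)\,d\mu=\int\mathbb P(\mathcal L_\varepsilon g\le h\le f)\,d\mu.\tag{6.1}$$

### 6.1 One thin slab

Set
$$w=\varepsilon^{2/3-0.01},\qquad\eta=\varepsilon^{1/3-0.01},\qquad\Lambda=\varepsilon^{-0.001}.$$
Let $h$ be Brownian, and let $h'$ be $M_{0,\varepsilon}h$ or $\mathcal L_\varepsilon h$. We write $\approx$ for equality up to a negligible error.

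By (M3) and (M4), the following hold on $[-\Lambda,\Lambda]$ outside a negligible event.

- $|h'-h|\le\eta/10$, and $h$ oscillates by at most $\eta/10$ over lengths $10w$.
- $h'(y)-h(y)$ uses only the increments of $h$ and the noise within distance $w$ of $y$.

In particular, such quantities are independent in separated regions, up to a negligible error.

**Lemma 6.1.** *For $a_0+4w\le a_1$ in $[-\Lambda,\Lambda]$, let $Y$ denote the increments of $h'$ on $[a_0+4w,a_1]$. Put*
$$J_+=h'(a_0+4w)-h(a_0),\qquad J_-=h(a_1+4w)-h'(a_1).$$
*The laws of $(J_+,Y,J_-)$ for $M$ and for $\mathcal L$ are at negligible total variation distance.*

*Proof.* We use frequencies $|k|\le C\sqrt{\log(1/\varepsilon)/w}$, with $C$ arbitrary. At these frequencies, all Gaussian factors below are polynomial in $\varepsilon$. Let $j_\pm$ be the characteristic functions of $J_\pm$.

*Step 1: factorization.* Adding the independent variable $h(a_0)-h'(a_0-4w)$ to $J_+$ produces an increment of the Brownian motion $h'$. So $j_-(k)j_+(k)\approx e^{-8wk^2}$. Since $|j_\pm|\le1$, each factor is bounded below by a power of $\varepsilon$.

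Complete $J_-$ in the same way, use the independent increments of $h'$, and divide by the two added factors. Uniformly over $|\Phi|\le1$, we obtain
$$\mathbb E[e^{ikJ_++ik'J_-}\Phi(Y)]\approx j_+(k)\,j_-(k')\,\mathbb E\Phi(Y).\tag{6.2}$$

*Step 2: computing $j_+$.* Define
$$E(p,p')=e^{4w(p^2+p'^2)}\,\mathbb E\exp\{ip[h'(0)-h(-4w)]+ip'[h(4w)-h'(0)]\}.$$
Then $E(p,p)=1$. Take the joint characteristic function of the increments of $h'$ on $[-8w,0]$ and $[0,8w]$, and factor it at $\pm4w$. This gives $E(0,p)E(p,p')E(p',0)\approx1$. Hence
$$E(p,0)\approx E(p,p')E(p',0).$$
A Gaussian computation gives $\partial_1E(p,p)=i\,\Upsilon(2ip)$, where
$$\Upsilon(b)=\mathbb E\big[(h'(0)-h(0))\,e^{b(h(4w)-h(-4w))/2-2wb^2}\big].$$
For real $b$, this is the mean growth at $0$ when $h$ has drift $b$ on $[-4w,4w]$. By locality and (M5), $\Upsilon(b)\approx\varepsilon b^2/4$ for $|b|\sqrt w\le\varepsilon^{-0.002}$.

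So the entire function $e^{-wb^2}(\Upsilon(b)-\varepsilon b^2/4)$ is negligible on the real axis. It is polynomially bounded in $1/\varepsilon$ on every strip $|\operatorname{Im}b|\le C\sqrt{\log(1/\varepsilon)/w}$. The three-lines theorem gives $\Upsilon(2ip)\approx-\varepsilon p^2$. Integrate the relation for $E$ in steps equal to a high power of $\varepsilon$. We get
$$j_\pm(k)\approx\exp(-4wk^2\mp i\varepsilon k^3/3).\tag{6.3}$$

*Step 3: inversion.* Each of $J_\pm$ contains an independent Gaussian summand of variance $2w$. So higher frequencies contribute an arbitrarily high power of $\varepsilon$ when $C$ is large. Also $|J_\pm|\le1$ outside a negligible event. Fourier inversion of (6.2) and (6.3) proves the lemma. ∎

### 6.2 Interpolation

Let $g_0$ be $-\infty$ except at finitely many points, and let $f_1$ be $+\infty$ except at finitely many points. Add to $g_0$ an independent bounded random constant with bounded density. With $\mathcal L$ and $M$ independent, put
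$$g_s=\mathcal L_{0,s}g_0,\qquad f_s(x)=\min_y[f_1(y)-M_{s,1}(x,y)],$$
$$Z(s)=\mathbb E\,\mu(g_s\le h\le f_s)=\mathbb E\big[\inf(B-g_s)+\inf(f_s-B)\big]_+.$$
By (M3), $Z$ is continuous at $0$ and $1$.

**Proposition 6.2.** *$Z(s+\varepsilon)-Z(s)=o(\varepsilon)$, uniformly for $s$ in compact subsets of $(0,1)$.*

*Proof.* Put $g=g_s$ and $f=f_{s+\varepsilon}$. By (6.1), both $Z(s)$ and $Z(s+\varepsilon)$ are the measure of
$$\mathcal C=\{h\ge g,\ h'\le f\}.$$
In the first case $h'=M_{0,\varepsilon}h$, and in the second $h'=\mathcal L_\varepsilon h$.

Up to negligible errors, we may assume $|h(0)|\le\Lambda$. We may also assume that both constraints are far from binding when $|x|\ge\Lambda/2$, and that $g$ oscillates by at most $\eta/10$ over lengths $10w$.

Let $f^-(x)=\min_{|y-x|\le10w}f(y)$. Say there is a *pinch* if $f^--g\le7\eta$ at some point of $w\mathbb Z\cap[-\Lambda,\Lambda]$.

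*Case 1: no pinch.* Read the two profiles from left to right, starting with $h$. At the first grid point where $h>f^--2\eta$, skip a length $4w$ and read $h'$. At the next grid point where $h'<g+2\eta$, skip $4w$ and read $h$ again. Continue in this way.

By the oscillation bounds, $h'\le f$ holds automatically while $h$ is being read, and $h\ge g$ holds automatically while $h'$ is being read. Since there is no pinch, both hold on the skipped intervals. So $\mathcal C$ is determined by the values read.

Each excursion from $h$ to $h'$ and back is independent of the earlier record, up to a negligible error. Sum Lemma 6.1 over the polynomially many possible endpoints, one excursion at a time. The two measures of $\mathcal C$ then differ negligibly.

*Case 2: a pinch.* The floor $g$ is a maximum of finitely many parabolic Airy processes. Fix one of them, $\tilde g$, which attains the maximum at the pinch. Fix also a unit interval whose middle third contains the pinch. There are $O(\Lambda)$ choices.

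By [Dau] and stationarity of the Airy process, we may replace $\tilde g$ on this interval by a Brownian motion with drift $O(\Lambda)$ and Lebesgue height. This costs a constant factor. Then $D=h-\tilde g$ and $\Sigma=(h+\tilde g)/2$ are independent.

Divide the interval into cells of length $\eta^2$. If $\mathcal C$ occurs with a pinch in cell $i$, then two things happen.

1. $D\ge0$ on the interval, and $D\le8\eta$ somewhere in cell $i$.
2. $\Sigma-f^-\le\eta$ at all grid points, and $\Sigma-f^-\ge-7\eta$ at some grid point of cell $i$.

The first event has measure $\lesssim\eta(\eta\Lambda)^2$. The factor $\eta$ comes from the height, and each side contributes $\eta\Lambda$ for staying positive.

On the second event, add to $\Sigma$ a bump of height $9\eta$ on cell $i$, supported on three cells. Its Cameron–Martin norm is bounded. So it changes the measure by a factor at most $\varepsilon^{-o(1)}$, up to a negligible error. Afterwards the grid maximum of $\Sigma-f^-$ lies in $[2\eta,10\eta]$ and is attained only in those three cells. These new events have bounded overlap, and their union has measure at most $8\eta$.

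Summing over $i$ and over the $O(\Lambda)$ choices, Case 2 contributes at most $\varepsilon^{-o(1)}\eta^4\Lambda^3=o(\varepsilon)$. ∎

*Proof of Theorem 2.4.* Proposition 6.2 gives $Z(0)=Z(1)$. Use (6.1) and let the random constant tend to zero:
$$\int_{h\ge g_0}\mathbb P(M_{0,1}h\le f_1)\,d\mu=\int_{h\ge g_0}\mathbb P(\mathcal L_{0,1}h\le f_1)\,d\mu.$$
Both sides are finite, and the sets $\{h\ge g_0\}$ form a generating $\pi$-system. So $M_{0,1}h$ and $\mathcal L_{0,1}h$ have the same law for $\mu$-almost every $h$.

Every Lipschitz function is a locally uniform limit of such $h$ with a uniform linear bound. The equality in law therefore holds for Lipschitz data. By decreasing limits, it holds for all upper semicontinuous data with a linear upper bound. The same proof works for any rational duration.

By the Markov property, $M$ has the multi-time marginals of $\mathcal L$ from each point. The characterization in [DZ] completes the proof. ∎

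## Appendix A. Proof of Lemma 3.5

Subtract $px$ from $h$, so that the slope is $0$. Put $A_k=2^{2^k}$ and $T_k=A_k^{2q+2}$. Call $z\in\mathbb Z^2$ *$k$-regular* if, for all $(s,x)$ in the unit square at $z$,
$$|u(s,x)|\le A_k,\qquad|h(s,y)-h(s,x)|\le2^{-k}|y-x|+A_k\quad\text{for }|y-x|\le4C_0T_k.$$

**Claim.** *For $k\ge k_0$ and each $z$, there are a box of size $O(T_{k+1})$ at $z$ and an event $\mathcal G_k(z)$ with the following properties. The event depends only on the noise in the box and on independent auxiliary randomness. It fails with probability at most $\exp(-\sqrt{A_k})$. If it holds and all lattice points of the box are $(k+1)$-regular, then $z$ is $k$-regular.*

*Proof.* Write $A=A_{k+1}$ and $t=T_{k+1}$. Place $z$ at $(t,0)$ and let $\varphi=h(0,\cdot)$, extended by constants outside the box. Auxiliary solutions use $W$ in the box and an independent noise outside it. We prove the upper bounds on increments; the lower bounds are symmetric.

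Let $(b_1,b_2,b_3)=2^{-k-1}(1,\frac54,\frac32)$. Choose $y_0$ so that $v(b_1)t-b_1y_0=v(b_3)t-b_3y_0$. Let
$$l_i(y)=\varphi(y_0)+b_i(y-y_0),\qquad V_i=Sl_i.$$
Let $\mathcal R$ be the region $[t-1,t+1]\times[-5C_0T_k,5C_0T_k]$. The event $\mathcal G_k(z)$ requires the following.

- The solutions of slopes $\pm A$ have gradient at most $2A$ in the box.
- $V_1\wedge V_3\ge V_2+t^{2/3}$ on $\mathcal R$.
- $V_3$ satisfies the bounds of $k$-regularity with $A_k/2$ in place of $A_k$.

The probability bound follows from Corollary 3.3, Gaussian concentration, the first claim of Proposition 3.4, and (3.10).

Define
$$\varphi^-=\min(\varphi,\ \varphi(y_0)-A(y-y_0)),\qquad l^+=\min(l_3,\ \varphi(y_0)+A(y-y_0)).$$
Then $\varphi^--l^+$ is nonincreasing, so $\partial_xS\varphi^-\le\partial_xSl^+$ by (2.1). At the bottom of the box, $(k+1)$-regularity gives
$$l_1\le(\varphi+A)\vee l_2,\qquad\varphi^-\le\varphi\le\varphi^-\vee(l_2+A),\qquad l^+\le l_3\le l^+\vee l_2.$$
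Apply Lemma 2.1, noting that $\gamma t^{2/3}\gtrsim A$. The first inequality gives $h\ge V_1-A-1$ on $\mathcal R$. The other two then give
$$|h-S\varphi^-|+|V_3-Sl^+|\le e^{-\sqrt A}\quad\text{on }\mathcal R.$$
These differences solve linear equations with bounded drift. The interior gradient estimate gives $u\le\partial_xV_3+Ce^{-\sqrt A}$, which proves the claim. ∎

Fix a small $\varepsilon$, depending on $q$, and choose $k_1$ with $T^\varepsilon\le A_{k_1}\le T^{2\varepsilon}$. By Corollary 3.3, all points within distance $2T^2$ are $k_1$-regular outside a negligible event. Times within $\sqrt T$ of $t_0$ then contribute $o(T)$ to $\Gamma$.

At later times, iterate the claim. If $z$ is not $k$-regular, then for some $j\ge k$ an event $\mathcal G_j$ fails within distance $CT_{j+1}$ of $z$. Therefore
$$|u(z)|^q\le C+\sum_{k_0\le j<k_1}A_{j+1}^q\,1\{\mathcal G_j\text{ fails within }CT_{j+1}\text{ of }z\}.\tag{A.1}$$

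Fix $j$ and tile the plane by squares of side $T_{j+1}^3$. In each square, count the subsquares of side $T_{j+1}$ that contain a failure. These counts have a bounded range of dependence. For large $k_0$, any fixed exponential moment of a count is at most $2$.

There are at most $C^n$ connected sets of $n$ squares through a given square. So outside a negligible event, every connected set of $n\ge T/T_{j+1}^3$ squares in our region has total count at most $Cn$.

For a path $X$, let $\Omega$ be the sum of $1+\operatorname{osc}X$ over unit time intervals. The $CT_{j+1}$-neighborhood of $X$ meets $O(\Omega/T_{j+1}^3)$ squares. The path spends time $O(T_{j+1})$ near each failing subsquare. So the $j$-th term of (A.1) contributes $O(\Omega A_{j+1}^qT_{j+1}^{-2})$ to the time integral, and this is summable in $j$.

Finally, the drift is bounded, so $\mathsf E\Omega\lesssim T$ and paths leaving the region contribute negligibly. ∎
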